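\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\St}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}

\title{Kelley's Method for Composite Convex and Submodular Objectives:\\
Exponential with Greedy Cuts, Polynomial with Move-to-Front Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The limited memory Kelley's method (\textsc{L-KM}) of Zhou, Gupta and Udell
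minimizes the sum of a smooth strongly convex function, of condition number
$\kappa$, and the Lov\'asz extension of a submodular function $F$ on $n$
elements. It halves its error every $O(\kappa M^2/\delta^2)$ iterations, where
$M$ and $\delta$ are the diameter and the pyramidal width of the base polytope.
The ratio $M/\delta$ is unbounded even for fixed $n$. We change only the rule
that selects the next cut, and obtain a method that halves its error every
$O(\kappa n^3)$ iterations for every real-valued submodular $F$. It stores at
most $n$ cuts and evaluates $F$ at most $2n$ times per iteration. We then prove
that a change is necessary. With the usual greedy cut, \textsc{L-KM}, the
original simplicial method (\textsc{OSM}), Fully-Corrective Frank-Wolfe and the
Fujishige-Wolfe algorithm all take $2^{\Omega(n)}$ iterations to reduce their
error by more than one percent on minimum cut instances with
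$O(n\log n)$-bit capacities. This holds for $\kappa=1$ and for every
tie-breaking rule. Finally, we show that the exponent $2$ of $M/\delta$ in the
rate of \textsc{L-KM} is optimal, even when $n$ is polylogarithmic in
$M/\delta$.
\end{abstract}

\section{Introduction}
Kelley's method \cite{Kelley} replaces a convex function by the maximum of
finitely many linear minorants, called cuts. It minimizes this model, and then
refines the model with the cut that is most violated at the minimizer. The
method is well suited to the composite problem
\begin{equation}\tag{$P$}\label{eq:P}
\text{minimize}\quad g(x)+f(x),
\end{equation}
where $g:\R^n\to\R$ is $\alpha$-strongly convex and $\beta$-smooth, and $f$ is
the Lov\'asz extension of a submodular function $F$. Here one can keep $g$
exact and model only $f$, and the greedy algorithm finds the most violated cut.
Keeping every cut gives Bach's \textsc{Original Simplicial Method}
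(\textsc{OSM}) \cite{Bach}. Keeping only the active cuts gives the
\textsc{Limited Memory Kelley's Method} (\textsc{L-KM}) of Zhou, Gupta and
Udell \cite{ZGU}.

Let $e^{(i)}$ be the difference between the optimal value of \eqref{eq:P} and
the $i$th lower bound, and let $\kappa=\beta/\alpha$. The main theorem of
\cite{ZGU} says that \textsc{L-KM} needs at most $n+1$ cuts, and that both
methods satisfy
\begin{equation}\label{eq:old}
e^{(i+1)}\le\Big(1-\frac{\delta^2}{4\kappa M^2}\Big)e^{(i)},
\end{equation}
where $M$ is the diameter and $\delta$ the pyramidal width of the base polytope
$B(F)$. The ratio $M/\delta$ can be exponential in the bit length of $F$. It is
natural to ask whether it can be replaced by a polynomial in $n$.

We answer this question in two parts. First, such a rate is attainable with the
same subproblem and the same memory update. Our \textsc{Move-to-Front Kelley's
Method} (\textsc{MF-KM}) obtains its new cut by moving a level set of the
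current iterate to the front of a stored permutation. For every submodular $F$,
it satisfies
\begin{equation}\label{eq:new}
e^{(i+1)}\le\Big(1-\frac{2}{\kappa n^3}\Big)e^{(i)}.
\end{equation}
Second, no such rate holds for the greedy cut, however much memory is allowed.
We construct cut functions on which \textsc{L-KM} and \textsc{OSM} make almost
no progress for $2^{\Omega(n)}$ iterations. The same instances show that the
Fujishige-Wolfe algorithm for submodular function minimization takes
exponential time. A second family shows that the exponent of $M/\delta$ in
\eqref{eq:old} cannot be lowered.

\medskip\noindent\textbf{Related Work:}
The rate \eqref{eq:old} is derived in \cite{ZGU} by duality from the analysis of
Fully-Corrective Frank-Wolfe (\textsc{FCFW}) by Lacoste-Julien and Jaggi
\cite{LJ}. Pe\~na and Rodr\'iguez \cite{PR} identified the pyramidal width with
the facial distance. Gupta, Mortagy and Pokutta \cite[Appendix C]{GMP} proved
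that $\delta=\Omega(n^{-3/2})$ for integer-valued $F$. This turns \eqref{eq:old}
into a pseudopolynomial bound of $O(\kappa n^3M^2)$ iterations per halving. The
rate \eqref{eq:new} removes both the factor $M^2$ and the integrality
assumption. Rates free of the pyramidal width were known for special polytopes
\cite{GM}, and for methods that project onto the polytope or its tangent cones
\cite{GMP}. Dadush, V\'egh and Zambelli \cite{DVZ} turn conditional gradient
methods into polynomial algorithms for submodular minimization by repeatedly
changing the norm. \textsc{MF-KM} uses neither projections onto $B(F)$ nor
rescaling.

Editing the stored permutations is a standard device in combinatorial submodular
minimization \cite{Schrijver,IO}. The closest precedent for our step is the
algorithm of Iwata and Orlin \cite{IO}, which reorders one permutation to
decrease a quadratic potential. The move-to-front operation is also known; see,
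for example, Graur, Jiang and Sidford \cite{GJS}. Our contribution here is the
selection rule and its linear rate for general $g$.

Wolfe's minimum-norm-point algorithm \cite{Wolfe}, run on $B(F)$ with the greedy
oracle, is called the Fujishige-Wolfe algorithm \cite{Fujishige,FI}.
Chakrabarty, Jain and Kothari \cite{CJK} gave a pseudopolynomial bound for it.
On general point sets, De Loera, Haddock and Rademacher \cite{DHR} proved an
exponential lower bound for Wolfe's algorithm with the minimum-norm insertion
rule. Disser and Mosis \cite{DM} recently did so for the linear optimization
rule, by simulating the simplex method. Neither result is about base polytopes,
and to our knowledge no superpolynomial lower bound was known there. Like
\cite{DM}, we use coordinates of very different scales. Like many lower bounds
since Klee and Minty \cite{KM}, ours makes the algorithm run a counter.
Nemirovski's slow example for Kelley's method \cite[Section 3.3.2]{Nesterov}
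concerns a different setting, in which the whole objective is modeled by cuts.

\medskip\noindent\textbf{Applications:}
Problem \eqref{eq:P} covers smooth strongly convex losses with submodular
regularizers, and its dual covers projections onto base polytopes
\cite{Bach,ZGU}. In these applications, \eqref{eq:new} is unaffected by the
relative sizes of the weights that define $F$. For $g=\frac12\|x\|^2$, it gives
a weakly polynomial minimum-norm-point algorithm for minimizing $F$. This
algorithm does not match the best running times for that task \cite{EN}.

\medskip\noindent\textbf{Summary of contributions:}
Section~\ref{sec:background} fixes notation. Section~\ref{sec:mf} presents
\textsc{MF-KM} and the rate \eqref{eq:new}. Section~\ref{sec:slow} constructs a
parallelotope on which fully corrective methods traverse an exponentially large
tree. Section~\ref{sec:lower} transfers this trajectory to base polytopes. This
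gives the exponential lower bound (Theorem~\ref{thm:cut}) and the optimality of
the exponent in \eqref{eq:old} (Theorem~\ref{thm:sharp}).

\section{Background and Notation}\label{sec:background}
Let $V$ be a set of $n\ge2$ elements, and let $F:2^V\to\R$ be submodular with
$F(\emptyset)=0$. We write $w(S)=\sum_{j\in S}w_j$. The indicator vector of $S$
is $\one_S$, and $\one_j=\one_{\{j\}}$. Norms are Euclidean for vectors and
spectral for matrices. The base polytope and the Lov\'asz extension are
\[
B(F)=\{w: w(V)=F(V),\ w(S)\le F(S)\ \ \forall S\subseteq V\},
\qquad f(x)=\max_{w\in B(F)}w^\top x.
\]
A permutation $\pi$ of $V$ defines a vertex $v_\pi$ of $B(F)$. Its $j$th
coordinate is $F(X\cup\{j\})-F(X)$, where $X$ is the set of predecessors of $j$
in $\pi$. If $\pi$ sorts $x$ in nonincreasing order, then $v_\pi^\top x=f(x)$
(see \cite{Bach}). Any vertex that attains $f(x)$ is a \emph{greedy vertex} at
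$x$.

Let $g^*$ be the Fenchel conjugate of $g$, and put $h(w)=-g^*(-w)$. Then $h$ is
$1/\alpha$-smooth and $1/\beta$-strongly concave:
\begin{equation}\label{eq:h}
-\frac{\|q\|^2}{2\alpha}\le h(w+q)-h(w)-\nabla h(w)^\top q
\le-\frac{\|q\|^2}{2\beta}.
\end{equation}
For a nonempty set $\V$ of vertices, consider the pair of subproblems
\begin{equation}\label{eq:sub}
\min_x\Big\{g(x)+\max_{v\in\V}v^\top x\Big\},
\qquad\max_{w\in\conv\V}h(w).
\end{equation}
We use the following facts from \cite[Section 4]{ZGU}. The two problems have the
same optimal value, and their unique solutions satisfy $x=\nabla h(w)$.
Moreover, $v^\top x\le w^\top x$ for every $v\in\V$, with equality if $v$ has
positive weight in a convex representation of $w$. When $\V$ contains all the
vertices, we write $x^\star,w^\star,p^\star$ for the solutions and the value.

At iteration $i\ge1$, the methods below solve \eqref{eq:sub} for a memory
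$\V^{(i-1)}$. We denote the solutions by $x^{(i)},w^{(i)}$ and the value by
$d^{(i)}$, and we put
\[
p^{(i)}=g(x^{(i)})+f(x^{(i)}),\qquad e^{(i)}=p^\star-d^{(i)},\qquad
\A^{(i)}=\{v\in\V^{(i-1)}:(v-w^{(i)})^\top x^{(i)}=0\}.
\]
The duality gap is $p^{(i)}-d^{(i)}=f(x^{(i)})-w^{(i)\top}x^{(i)}\ge e^{(i)}$.

\medskip\noindent\textbf{Greedy-cut methods:}
A \emph{greedy-cut method} sets $\V^{(i)}=\B^{(i)}\cup\{v^{(i)}\}$, where
$v^{(i)}$ is a greedy vertex at $x^{(i)}$ and $\B^{(i)}$ is any subset of
$\V^{(i-1)}$ whose convex hull contains $w^{(i)}$. The choice
$\B^{(i)}=\A^{(i)}$ is \textsc{L-KM}. The choice $\B^{(i)}=\V^{(i-1)}$ is
\textsc{OSM}, or equivalently \textsc{FCFW}. The class also contains the method
\textsc{L-FCFW} of \cite{ZGU}.

\medskip\noindent\textbf{Wolfe's algorithm:}
Let $g=\frac12\|x\|^2$, so that $h(w)=-\frac12\|w\|^2$ and $x=-w$. A
\emph{corral} is an affinely independent set $Q$ such that the minimum-norm
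point $w$ of $\aff Q$ has positive barycentric coordinates. We need only one
property of Wolfe's algorithm \cite{Wolfe}. A major cycle starts at a corral $Q$
with point $w$, and finds a vertex $v$ minimizing $w^\top v$. If
$w^\top v<\|w\|^2$, the cycle ends at a corral contained in $Q\cup\{v\}$ whose
point has strictly smaller norm. This point need not be optimal over
$\conv(Q\cup\{v\})$, so Wolfe's algorithm requires a separate argument. For this
algorithm, $w^{(i)}$ is the point at the start of the $i$th major cycle, and
$d^{(i)}=h(w^{(i)})$.

The longer proofs are given in the appendices.

\section{Move-to-Front Kelley's Method}\label{sec:mf}
The greedy vertex is the most violated cut, but it may be very far from the
stored vertices. A step toward it must then be short. We look instead for a cut
whose violation is large compared with its distance from a stored vertex.

For a permutation $\pi$ and a set $S$, let $\pi^S$ list first $S$ and then
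$V\setminus S$, each in the order of $\pi$. Given $x$, sort its coordinates as
$x_{[1]}\ge\dots\ge x_{[n]}$. For $1\le k<n$, let $S_k$ consist of the first $k$
elements, and put $\Delta_k=x_{[k]}-x_{[k+1]}$. Summation by parts gives
\begin{equation}\label{eq:abel}
x^\top q=\sum_{k=1}^{n-1}\Delta_k\,q(S_k)\qquad\text{whenever }q(V)=0.
\end{equation}

\begin{lemma}\label{lem:front}
Let $S=S_k$, $s=F(S)-v_\pi(S)\ge0$ and $q=v_{\pi^S}-v_\pi$. Then
$x^\top q\ge\Delta_ks$ and $\|q\|^2\le2s^2$.
\end{lemma}
\begin{proof}
Passing from $\pi$ to $\pi^S$ shrinks the predecessor set of each element of
$S$, and enlarges that of every other element. By submodularity, $q\ge0$ on $S$
and $q\le0$ outside $S$. Since $S$ is a prefix of $\pi^S$, we have $q(S)=s$ and
$q(V\setminus S)=-s$. Both claims follow.
\end{proof}

Algorithm~\ref{alg:mf} uses this lemma to score each pair $(k,\pi)$ without
computing the corresponding vertex. Each vertex in memory is stored with one
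permutation that generates it. An iteration evaluates $F$ on the prefixes of two
permutations, and all the scores can be found in $O(n^2)$ arithmetic operations.

\begin{algorithm}[ht]
\caption{\textsc{MF-KM}: Move-to-Front Kelley's Method for \eqref{eq:P}}
\label{alg:mf}
\begin{algorithmic}[1]
\Require smooth $\alpha$-strongly convex $g$, submodular $F$, tolerance
$\epsilon\ge0$
\Ensure $\epsilon$-suboptimal solution to \eqref{eq:P}
\State choose any permutation $\pi$ and set $\V^{(0)}=\{v_\pi\}$
\For{$i=1,2,\dots$}
\State \textbf{Convex subproblem.} Solve \eqref{eq:sub} for $\V^{(i-1)}$. Obtain
$x^{(i)}$ and convex weights $\lambda$ with $w^{(i)}=\sum_\pi\lambda_\pi v_\pi$.
\State \textbf{Submodular subproblem.} Sort $x^{(i)}$ and compute $S_k$,
$\Delta_k$ and $F(S_k)$ for $1\le k<n$.
\State \textbf{Stopping condition.} If $p^{(i)}-d^{(i)}\le\epsilon$, return
$x^{(i)}$.
\State \textbf{Select a cut.} Choose an index $k$ and a stored permutation $\pi$
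that maximize
\[
\psi_{k,\pi}=\max\Big\{\Delta_kD-\frac{D^2}{\alpha}:\
0\le D\le\lambda_\pi\big(F(S_k)-v_\pi(S_k)\big)\Big\}.
\]
\State \textbf{Update memory.} Set $\V^{(i)}=\A^{(i)}\cup\{v_{\pi^{S_k}}\}$.
\EndFor
\end{algorithmic}
\end{algorithm}

The new rule preserves the structural properties of \textsc{L-KM}.

\begin{lemma}\label{lem:memory}
In \textsc{MF-KM}, every set $\V^{(i)}$ is affinely independent and has at most
$n$ elements. At each iteration that does not stop, the selected score $\psi$ is
positive and $d^{(i+1)}\ge d^{(i)}+\psi$. The method stops after finitely many
iterations, even for $\epsilon=0$.
\end{lemma}

Its rate of convergence does not involve $F$.

\begin{theorem}\label{thm:rate}
Let $g$ be $\alpha$-strongly convex and $\beta$-smooth, let
$\kappa=\beta/\alpha$, and let $F$ be any submodular function. Every iteration
of \textsc{MF-KM} that does not stop satisfies
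\[
p^\star-d^{(i+1)}\le\Big(1-\frac2{\kappa n^3}\Big)(p^\star-d^{(i)}).
\]
The iterates and the duality gap also converge linearly, since
\[
\|x^{(i)}-x^\star\|^2\le\frac{2e^{(i)}}{\alpha},\qquad
p^{(i)}-d^{(i)}\le\max\Big\{2e^{(i)},\ M\sqrt{2e^{(i)}/\alpha}\Big\}.
\]
\end{theorem}

\begin{remark}
The bounds \eqref{eq:old} and \eqref{eq:new} each hold for one step from any
affinely independent memory. One may therefore try both cuts at each iteration
and keep the one that gives the larger lower bound. This attains the better of
the two rates, still with at most $n$ cuts in each subproblem.
\end{remark}

\begin{corollary}\label{cor:sfm}
Let $F$ be integer-valued with $|F|\le U$, where $U\ge1$, and let
$g=\frac12\|x\|^2$. After $O(n^3\log(nU))$ iterations of \textsc{MF-KM} with
$\epsilon=0$, the set $\{j:w^{(i)}_j<-1/(2n)\}$ minimizes $F$.
\end{corollary}
\begin{proof}
By Fujishige's theorem \cite{Fujishige,FI}, the set $\{j:w^\star_j<0\}$
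minimizes $F$, and every sublevel set $S$ of $w^\star$ has $w^\star(S)=F(S)$. So
each coordinate of $w^\star$ is a fraction with denominator at most $n$, and it
suffices to have $\|w^{(i)}-w^\star\|<1/(2n)$. Now apply
Theorem~\ref{thm:rate} with $e^{(1)}\le\frac12\|w^{(1)}\|^2\le2nU^2$.
\end{proof}

\section{A slow trajectory}\label{sec:slow}
We now turn to lower bounds, beginning with the minimum-norm-point problem on a
parallelotope $Z$. One generator of $Z$ is short, and a step along it alone
would remove almost all the error. The other generators, called
\emph{switches}, are long. A few switches always look slightly profitable, so
the oracle includes them and the step is tiny. Once a switch has received enough
weight it stops looking profitable, but it then turns on the next switch. The
switches are wired so that this process traverses a tree.

\paragraph{The parallelotope.}
Fix integers $b,L\ge2$ and a number $0<\zeta\le1/20$. Put
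\begin{equation}\label{eq:param}
K=4L,\qquad\theta=\frac{\zeta}{10K^2},\qquad
\text{and fix an integer }R\ge\sqrt b/\theta.
\end{equation}
A switch is a triple $j=(\ell,q,a)$ with \emph{level} $\ell\in\{1,\dots,L\}$,
\emph{bank} $q\in\{1,\dots,b\}$ and \emph{position} $a\in\{0,\dots,b\}$. Let $J$
be the set of switches, and let $m=|J|=Lb(b+1)$. The scale of a switch is
\[
H_{(\ell,q,a)}=(b+a)R^{\ell+1}.
\]
Increasing the position multiplies the scale by at least $1+\frac1{2b}$. Moving
to any switch of a deeper level multiplies it by at least $R/2$.

For $t\in\R^J$ and $\ell\ge1$, let $\tau_{\ell,a}=\sum_qt_{(\ell,q,a)}$. Set
$\tau_{0,0}=1$, and $\tau_{0,a}=0$ for $a\ge1$. The \emph{signal} of a switch is
the affine function
\[
s_{(\ell,q,a)}(t)=\begin{cases}t_{(\ell,q,a-1)}&\text{if }a\ge1,\\
\tau_{\ell-1,q-1}-\tau_{\ell-1,q}&\text{if }a=0.\end{cases}
\]
Define an affine map $\mu\mapsto w=W(\mu)$ of $\R^{\{0\}\cup J}$ by
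\begin{equation}\label{eq:W}
w_0=\tfrac12-2\mu_0,\qquad t_j=H_j^2\mu_j,\qquad
\xi_j=t_j+\theta\big(K-1-Ks_j(t)\big),\qquad w_j=\xi_j/H_j.
\end{equation}
Let $Z$ be the image of the unit cube, and let $u=W(0)$. Then
$W(\mu)=u+\mu_0z_0+\sum_{j\in J}\mu_jz_j$, where
\begin{equation}\label{eq:z}
z_0=-2\cdot\one_0,\qquad
z_j=H_j\one_j-K\theta\sum_{j'}\sigma_{j'j}\frac{H_j^2}{H_{j'}}\one_{j'},
\qquad\sigma_{j'j}=\frac{\partial s_{j'}}{\partial t_j}.
\end{equation}
Call $j'$ a \emph{target} of $j$ if $\sigma_{j'j}\ne0$. The targets of
$(\ell,q,a)$ are $(\ell,q,a+1)$ and $(\ell+1,a+1,0)$, with $\sigma=1$, and
$(\ell+1,a,0)$, with $\sigma=-1$, whenever these triples lie in $J$.

\begin{lemma}\label{lem:orth}
The $J\times J$ matrix with columns $z_j/H_j$ equals $I+E$, where
$\|E\|\le\zeta$. In particular, the generators of $Z$ are linearly independent.
\end{lemma}
\begin{proof}
Targets within a level contribute at most one entry to each row and each column
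of $E$, of size at most $K\theta$. The remaining entries have size at most
$2K\theta/R$, with at most $2b$ in each row and two in each column. Hence
$\|E\|\le K\theta+4K\theta\sqrt b/R\le2K\theta\le\zeta$.
\end{proof}

\paragraph{The tree.}
The nodes are the words $\nu=(a_1,\dots,a_{|\nu|})$ over $\{0,\dots,b\}$, of
length at most $L$, in which only the last letter may be $0$. The root is the
empty word. The children of a node are its extensions by one letter, ordered
from left to right by that letter. There are more than $b^L$ nodes. With the
convention $a_0=1$, define
\[
P(\nu)=\{(\ell,a_{\ell-1},a_\ell):1\le\ell\le|\nu|\},\qquad
v_\nu=u+z_0+\sum_{j\in P(\nu)}z_j.
\]
If $\nu$ is not the root, let $j(\nu)$ be the deepest switch in $P(\nu)$.

List the nodes in postorder, so that each node follows the subtrees of its
children. The \emph{stack} $\St(\nu)$ consists of the children of $\nu$, the
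left siblings of $\nu$, and the left siblings of its ancestors. Postorder has
three elementary properties.
\begin{itemize}
\item[(T1)] The first node is $(0)$, and its stack is empty.
\item[(T2)] The nodes before $\nu$ are the members of $\St(\nu)$ and their
descendants.
\item[(T3)] If $\nu'$ is the node after $\nu$, then $\St(\nu')$ is obtained from
$\St(\nu)$ by deleting the children of $\nu$ and adding $\nu$.
\end{itemize}

At the node $\nu$, call a switch \emph{on} if it lies in $P(\nu)$,
\emph{finished} if it equals $j(\omega)$ for some $\omega\in\St(\nu)$, and
\emph{off} otherwise. These classes are disjoint, and the switches $j(\omega)$
are distinct. For $\omega\in\St(\nu)$, the set $P(\omega)$ consists of
$j(\omega)$ and the on switches at shallower levels. Therefore
\[
Q_\nu=\{u\}\cup\{v_\omega:\omega\in\St(\nu)\}
\]
is affinely independent. Let $w_\nu$ be the minimum-norm point of $\aff Q_\nu$.
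The next lemma locates this point.

\begin{lemma}\label{lem:state}
Each $Q_\nu$ is a corral. Write $w_\nu=W(\mu)$, define $t$ and $\xi$ by
\eqref{eq:W}, and put $y_j=z_j^\top w_\nu$. Then $0\le\mu_0\le\theta^2$ and
$y_0=-1+4\mu_0$. Moreover:
\begin{itemize}
\item if $j$ is finished, then $t_j$, $\xi_j$ and $y_j$ are within $\zeta$ of
$1$;
\item if $j$ is on, then $\xi_j$ and $y_j$ are within $\zeta\theta$ of
$-\theta$;
\item if $j$ is off, then $\xi_j$ and $y_j$ are within $\zeta\theta$ of
$(K-1)\theta$.
\end{itemize}
\end{lemma}

These estimates determine the answer of the oracle. They also show that
remembering old vertices does not help.

\begin{corollary}\label{cor:oracle}
The following hold at every node $\nu$.
\begin{enumerate}
\item[(a)] The vertex $v_\nu$ is the unique minimizer of $w_\nu^\top v$ over
$Z$, and $0<\|w_\nu\|^2-w_\nu^\top v_\nu\le1+\zeta$.
\item[(b)] If $\omega$ precedes $\nu$ and $\omega\notin\St(\nu)$, then
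$w_\nu^\top v_\omega>\|w_\nu\|^2$.
\item[(c)] If $w_Z$ is the minimum-norm point of $Z$, then
$\|w_\nu\|^2-\|w_Z\|^2\ge0.99\,(\|u\|^2-\|w_Z\|^2)>0$.
\end{enumerate}
\end{corollary}

\begin{theorem}\label{thm:traj}
Start a greedy-cut method for minimizing $\frac12\|w\|^2$ over $Z$ from the
memory $\{u\}$. If $\nu$ is the $i$th node in postorder, then $w^{(i)}=w_\nu$
and $v^{(i)}=v_\nu$. If $\zeta\le1/(20b)$, the same holds for Wolfe's algorithm.
\end{theorem}

\section{L-KM (and OSM) take exponential time}\label{sec:lower}
The parallelotope $Z$ is not a base polytope. However, after doubling the
coordinates, each generator splits into a bundle of arcs of a digraph. Along the
trajectory, the greedy algorithm takes either all the arcs in a bundle or none
of them. This gives our main lower bound.

\begin{theorem}\label{thm:cut}
For all integers $b,L\ge2$, there is an integer-valued submodular function $F$
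on $n=2Lb(b+1)+3$ elements with the following properties. It is the sum of a
modular function and the cut function of a weighted digraph with $O(n)$ arcs,
and
\[
\log\max_S|F(S)|=O\big(b\log b+L\log(bL)\big).
\]
Let $g=\frac12\|x\|^2$. Start any greedy-cut method, or the Fujishige-Wolfe
algorithm, at the unique vertex of $B(F)$ of least norm. Then for every
$i\le b^L$:
\begin{enumerate}
\item the greedy vertex at $x^{(i)}$ is unique;
\item $e^{(i)}\ge0.99\,e^{(1)}>0$;
\item if $V$ is ordered by nondecreasing $w^{(i)}$, then no prefix minimizes
$F$.
\end{enumerate}
\end{theorem}

By the first item, tie-breaking plays no role. By the third, the usual rounding
of an iterate to a set does not find a minimizer early. Taking $b=2$ and $b=L$
gives the two parts of the next statement.

\begin{corollary}\label{cor:exp}
\textsc{L-KM}, \textsc{OSM}, \textsc{L-FCFW}, \textsc{FCFW} and the
Fujishige-Wolfe algorithm need at least $2^{(n-3)/12}$ iterations on a family of
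minimum cut instances with $O(n\log n)$-bit capacities. On another family, with
$U=\max_S|F(S)|\to\infty$ and $n=O(\log^3U)$, they need $U^{\Omega(1)}$
iterations.
\end{corollary}

On the first family, \textsc{MF-KM} finds a minimum cut in $O(n^4\log n)$
iterations by Corollary~\ref{cor:sfm}.

There is a second way to reach a base polytope. By Lemma~\ref{lem:orth}, $Z$ is
almost a box, and the distortion can be absorbed into $g$. This allows $R$ to be
close to $\sqrt b$. Each level then multiplies the number of iterations by $b$,
but multiplies $M/\delta$ by only about $\sqrt b$.

\begin{theorem}\label{thm:sharp}
For every $\eta\in(0,1)$, there are a constant $C$ and instances of \eqref{eq:P}
with $M/\delta\to\infty$ that have the following properties. The function $g$ is
quadratic with $\kappa\le1+\eta$, the function $F$ is the cut function of a
directed matching with integer capacities, and $n\le\log^C(M/\delta)$. From a
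suitable initial vertex, every greedy-cut method satisfies
\[
e^{(i)}\ge0.99\,e^{(1)}>0\qquad\text{for all }i\le(M/\delta)^{2-\eta}.
\]
\end{theorem}

By \eqref{eq:old}, $O(\kappa M^2/\delta^2)$ iterations always suffice to halve
the error. Theorem~\ref{thm:sharp} rules out every bound of the form
$\mathrm{poly}(n,\kappa)\,(M/\delta)^c$ with $c<2$.

\section{Conclusion}
With the greedy cut, the rate of Zhou, Gupta and Udell has the optimal exponent
in $M/\delta$, and no memory policy gives a rate polynomial in $n$ and $\kappa$.
With the move-to-front cut, $n$ stored vertices suffice for such a rate. We do
not know whether the factor $n^3$ in Theorem~\ref{thm:rate} is optimal. Our
lower bounds are worst-case statements for a specified initial vertex, and
Theorem~\ref{thm:sharp} uses a condition number arbitrarily close to one rather
than equal to one.

\appendix
\section{Move-to-Front Kelley's Method (Section \ref{sec:mf})}
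Throughout this appendix, we fix an iteration and write $x,w,e$ for
$x^{(i)},w^{(i)},e^{(i)}$.

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:memory}}]
Apply \eqref{eq:abel} to the difference between $w$ and the vertex of the
permutation that sorts $x$. This gives
\[
p^{(i)}-d^{(i)}=\sum_k\sum_\pi\Delta_k\lambda_\pi\big(F(S_k)-v_\pi(S_k)\big).
\]
If the method does not stop, some term is positive, and so is its score. Hence
the selected pair $(k,\pi)$ has $\psi>0$. This forces $\Delta_k>0$,
$\lambda_\pi>0$ and $s=F(S_k)-v_\pi(S_k)>0$.

Let $v$ be the new vertex, and let $q=v-v_\pi$. As $v_\pi$ is active,
Lemma~\ref{lem:front} gives $v^\top x\ge w^\top x+\Delta_ks>w^\top x$. Thus
$v\notin\aff\A^{(i)}$, and affine independence follows by induction, as in
\cite{ZGU}. All vertices lie in the hyperplane of vectors with coordinate sum
$F(V)$, so $|\V^{(i)}|\le n$.

For $0\le D\le\lambda_\pi s$, the point $w+(D/s)q$ is obtained by moving weight
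$D/s$ from $v_\pi$ to $v$. It lies in $\conv\V^{(i)}$, because $\A^{(i)}$
contains every vertex of positive weight. By \eqref{eq:h} and
Lemma~\ref{lem:front},
\[
d^{(i+1)}\ge h\big(w+(D/s)q\big)\ge d^{(i)}+\Delta_kD-D^2/\alpha.
\]
Maximizing over $D$ gives $d^{(i+1)}\ge d^{(i)}+\psi$. In particular no memory
repeats, so the method is finite.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:rate}}]
Suppose the iteration does not stop, so that $e>0$ by Lemma~\ref{lem:memory}.
Put $q=w^\star-w$ and $D_k=q(S_k)$. Since $q(V)=0$,
\[
D_k^2=\Big(q^\top\big(\one_{S_k}-\tfrac12\one_V\big)\Big)^2\le\frac n4\|q\|^2,
\qquad\text{and hence}\qquad\sum_kD_k^2\le\frac{n^2}4\|q\|^2.
\]
Now \eqref{eq:h} and \eqref{eq:abel} give
\[
e\le x^\top q-\frac{\|q\|^2}{2\beta}
\le\sum_{k=1}^{n-1}\Big(\Delta_kD_k-\frac{2D_k^2}{\beta n^2}\Big).
\]
Choose $k$ whose summand is at least $e/n$. Then $D_k>0$. Since
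$w^\star\in B(F)$,
\[
D_k\le F(S_k)-w(S_k)=\sum_\pi\lambda_\pi\big(F(S_k)-v_\pi(S_k)\big).
\]
There are at most $n$ terms, so some $\pi$ contributes at least $D_k/n$. Let
$t=2/(\kappa n^2)$, and note that $t\le1/n$. The value $D=tD_k$ is therefore
admissible in the definition of $\psi_{k,\pi}$, and
\[
\psi_{k,\pi}\ge t\Delta_kD_k-\frac{t^2D_k^2}\alpha
=t\Big(\Delta_kD_k-\frac{2D_k^2}{\beta n^2}\Big)\ge\frac{2e}{\kappa n^3}.
\]
The selected score is at least as large, so Lemma~\ref{lem:memory} gives the
rate.

The model in \eqref{eq:sub} is $\alpha$-strongly convex, is minimized at $x$,
and is at most $p^\star$ at $x^\star$. Hence
$\frac\alpha2\|x-x^\star\|^2\le e$. Finally, let $G=p^{(i)}-d^{(i)}$. Moving
from $w$ toward a greedy vertex shows that $e\ge tG-t^2M^2/(2\alpha)$ for all
$t\in[0,1]$. If $G\ge M^2/\alpha$, take $t=1$ to get $G\le2e$. Otherwise take
$t=\alpha G/M^2$ to get $G\le M\sqrt{2e/\alpha}$.
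\end{proof}

\section{A slow trajectory (Section \ref{sec:slow})}
We will use $K\ge8$, $K^2\theta=\zeta/10$ and $\theta\le\zeta/640$. We first
check that the signals encode the tree.

\begin{lemma}\label{lem:signal}
Fix a node $\nu$, and let $\bar t\in\{0,1\}^J$ be the indicator vector of the
finished switches.
\begin{enumerate}
\item[(a)] Every on or finished switch of level $\ell$ has $\ell\le|\nu|+1$ and
lies in bank $a_{\ell-1}$.
\item[(b)] If $j$ is on or off, then its target in the same level, if any, is
off. If $j$ is finished, that target is on or finished.
\item[(c)] We have $s_j(\bar t)=0$ if $j$ is off, and $s_j(\bar t)=1$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
At a level $\ell\le|\nu|$, the positions below $a_\ell$ in bank $a_{\ell-1}$ are
finished, and position $a_\ell$ in that bank is on. If $\nu$ has children, then
all of bank $a_{|\nu|}$ at level $|\nu|+1$ is finished. All other switches are
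off. This proves (a) and (b), and also (c) for positions $a\ge1$.

Let $\hat a_\ell$ be the number of finished switches at level $\ell\ge1$, and
let $\hat a_0=1$. At $\bar t$, the quantity $\tau_{\ell,a}$ equals $1$ for
$a<\hat a_\ell$ and $0$ otherwise. So $s_{(\ell,q,0)}(\bar t)$ equals $1$ if
$q=\hat a_{\ell-1}$, and $0$ otherwise. For $\ell\le|\nu|+1$ we have
$\hat a_{\ell-1}=a_{\ell-1}$. This is the bank described above, or $0$ if there
is no such bank. For $\ell>|\nu|+1$ we have $\hat a_{\ell-1}\in\{0,b+1\}$, which
is not the index of a bank. This proves (c) for $a=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:state}}]
Put $\gamma=2K\theta\le\zeta/40$. Choose any $t_j\in[1-\gamma,1+\gamma]$ for
each finished switch $j$. For $\omega\in\St(\nu)$, give $v_\omega$ the weight
$t_{j(\omega)}/H_{j(\omega)}^2$, and give $u$ the remaining weight. Write the
resulting point as $w=W(\mu)$, and put $y_j=z_j^\top w$. The chosen values $t_j$
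agree with \eqref{eq:W}. We prove the estimates for every such $w$, and then
show that one of these points is $w_\nu$.

\emph{Weights.} For $\ell\ge0$, the total weight of the vertices $v_\omega$ with
$|\omega|>\ell$ is at most
\[
\sum_{\ell'>\ell}\frac{2(b+1)}{b^2R^{2\ell'+2}}\le\frac4{bR^{2\ell+4}}.
\]
With $\ell=0$, this gives $0\le\mu_0\le\theta^2$, so all the weights are
positive. For an on switch $j$ of level $\ell$, it gives
$0\le t_j\le16b/R^2\le16\theta^2\le\gamma$. An off switch has $t_j=0$. Thus
$\|t-\bar t\|_\infty\le\gamma$.

\emph{Coordinates.} By Lemma~\ref{lem:signal}(a), each sum $\tau_{\ell,a}$ has
at most one term that is not off. Hence $|s_j(t)-s_j(\bar t)|\le2\gamma$.
Replacing $s_j(t)$ by $s_j(\bar t)$ therefore changes $\xi_j$ by at most
$2\gamma K\theta=0.4\,\zeta\theta$. By Lemma~\ref{lem:signal}(c),
\begin{equation}\label{eq:xi}
|\xi_j+\theta|\le\frac{\zeta\theta}2\ \ (j\text{ on}),\qquad
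|\xi_j-(K-1)\theta|\le\frac{\zeta\theta}2\ \ (j\text{ off}),\qquad
|\xi_j-t_j|\le2\theta\ \ (j\text{ finished}).
\end{equation}
In particular $|\xi_j|\le1.1$ for all $j$, and $|\xi_j|\le K\theta$ if $j$ is
off.

\emph{Inner products.} By \eqref{eq:z}, we have $y_0=-1+4\mu_0$ and
\[
y_j=\xi_j-K\theta\sum_{j'}\sigma_{j'j}(H_j/H_{j'})^2\xi_{j'}.
\]
The targets in the next level contribute at most
$2\cdot K\theta\cdot(4/R^2)\cdot1.1\le\theta^2$ in absolute value. If $j$ is on
or off, its target in the same level is off, and contributes at most
$K^2\theta^2=0.1\,\zeta\theta$. Together with \eqref{eq:xi}, this proves the
claims for on and off switches. If $j$ is finished, we get
\[
|y_j-t_j|\le2\theta+1.1K\theta+\theta^2\le\gamma.
\]
So $t_j$, $\xi_j$ and $y_j$ are all within $2\gamma\le\zeta$ of $1$.

\emph{A fixed point.} If the stack is empty, then $w=u=w_\nu$ and we are done.
Otherwise, for a finished switch $j=j(\omega)$, let
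$\Gamma_j=(v_\omega-u)^\top w$. This is the sum of $y_0$, $y_j$ and at most $L$
terms $y_{j'}$ with $j'$ on. Therefore
\[
|\Gamma_j-(t_j-1)|\le4\theta^2+(2\theta+1.1K\theta+\theta^2)+2L\theta
\le1.85K\theta+5\theta^2\le\gamma.
\]
So the continuous map $(t_j)\mapsto(t_j-\Gamma_j)$, on the finished coordinates,
sends the cube with sides $[1-\gamma,1+\gamma]$ into itself. By Brouwer's
theorem it has a fixed point, at which every $\Gamma_j$ vanishes. The
corresponding point $w\in\aff Q_\nu$ is orthogonal to all the vectors
$v_\omega-u$, and hence equals $w_\nu$. Its weights are positive, so $Q_\nu$ is
a corral.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:oracle}}]
Recall that $w_\nu^\top v=\|w_\nu\|^2$ for every $v\in Q_\nu$.

(a) By Lemma~\ref{lem:state}, $y_j<0$ for $j\in\{0\}\cup P(\nu)$, and $y_j>0$
for every other $j$. So $v_\nu$ is the unique minimizer. Also
$\|w_\nu\|^2-w_\nu^\top v_\nu=-y_0-\sum_{j\in P(\nu)}y_j$, which is positive and
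at most $1+2L\theta\le1+\zeta$.

(b) By (T2), $\omega$ is a proper descendant of some $\omega'\in\St(\nu)$. Write
$j(\omega')=(\ell,q,a)$. The next switch of $P(\omega)$ lies in bank $a$ of
level $\ell+1$. Either $\ell=|\nu|+1$, or $\ell\le|\nu|$ and $a<a_\ell$. In both
cases this switch is off, by Lemma~\ref{lem:signal}(a). Every switch has
$y_j\ge-2\theta$, so
\[
w_\nu^\top(v_\omega-v_{\omega'})\ge(K-2)\theta-2L\theta>0.
\]

(c) The set $Z$ is the product of the interval $[-\frac32,\frac12]$, in
coordinate $0$, and a parallelotope in $\R^J$. Setting coordinate $0$ of $w_\nu$
to zero thus gives a point of $Z$, and
\[
\|w_\nu\|^2-\|w_Z\|^2\ge(\tfrac12-2\theta^2)^2.
\]
This applies in particular to $u=w_{(0)}$. On the other hand,
$|u_j|\le K\theta/H_j$ for $j\in J$, and $\sum_jH_j^{-2}\le1$. So
$\|u\|^2\le\frac14+K^2\theta^2$. The claim follows from $K\theta\le1/1600$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:traj}}]
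\emph{Greedy-cut methods.} We show by induction that the $i$th node $\nu$
satisfies
\begin{equation}\label{eq:inv}
Q_\nu\subseteq\V^{(i-1)}\subseteq
\{u\}\cup\{v_\omega:\omega\text{ precedes }\nu\}.
\end{equation}
For $i=1$ this follows from (T1). Assume \eqref{eq:inv}. By
Corollary~\ref{cor:oracle}(b), every $v\in\V^{(i-1)}$ has
$w_\nu^\top v\ge\|w_\nu\|^2$, with equality exactly on $Q_\nu$. Since
$w_\nu\in\conv Q_\nu$, it follows that $w^{(i)}=w_\nu$. It also follows that a
convex representation of $w_\nu$ over $\V^{(i-1)}$ uses only $Q_\nu$. As $Q_\nu$
is a corral, it uses all of $Q_\nu$. Thus $Q_\nu\subseteq\B^{(i)}$. By
Corollary~\ref{cor:oracle}(a), the new vertex is $v_\nu$. Now (T3) gives
\eqref{eq:inv} for the next node.

\emph{Wolfe's algorithm.} Suppose the current corral is $Q_\nu$, and let $\nu'$
be the next node. The algorithm inserts $v_\nu$ and ends the cycle at a corral
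$Q''$ with point $w''$. We must show that $Q''=Q_{\nu'}$. Put $w=w_\nu$,
$w'=w_{\nu'}$ and $H=H_{j(\nu)}$. By the first part of the proof, $w'$ is the
minimum-norm point of $X=\conv(Q_\nu\cup\{v_\nu\})$.

The weight of $v_\nu$ in $w'$ is at most $(1+\zeta)/H^2$, and the other members
of $Q_{\nu'}$ lie in $Q_\nu$. So Corollary~\ref{cor:oracle}(a) gives
$w^\top(w-w')\le(1+\zeta)^2/H^2$. The switch $j(\nu)$ is on at $\nu$ and
finished at $\nu'$. Comparing this coordinate gives $\|w-w'\|\ge(1-\zeta)/H$.
Since $w''\in X$ and $\|w''\|<\|w\|$, we obtain
\begin{equation}\label{eq:close}
\begin{aligned}
\|w''-w'\|^2&\le\|w''\|^2-\|w'\|^2<\|w\|^2-\|w'\|^2\\
&=2w^\top(w-w')-\|w-w'\|^2\le\frac{(1+3\zeta)^2}{H^2}.
\end{aligned}
\end{equation}

We claim that $Q_{\nu'}\subseteq Q''$. The vertex $v_\nu$ lies in $Q''$, because
the norm has decreased. If $u\notin Q''$, then $w''_0=-\frac32$ while $w'_0>0$,
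contrary to \eqref{eq:close}. Suppose that $v_\omega\notin Q''$ for some
$\omega\in\St(\nu')\setminus\{\nu\}$, and put $j=j(\omega)$. No other member of
$Q_\nu\cup\{v_\nu\}$ uses $z_j$. So the coefficient $\mu_j$ is zero for $w''$,
whereas it is at least $(1-\zeta)/H_j^2$ for $w'$. By (T3), $\omega$ is a left
sibling of $\nu$ or of an ancestor of $\nu$. Hence
$H\ge(1+\frac1{2b})H_j\ge(1+10\zeta)H_j$. Lemma~\ref{lem:orth} now gives
\[
\|w''-w'\|\ge\frac{(1-\zeta)^2}{H_j}\ge\frac{(1-2\zeta)(1+10\zeta)}H
\ge\frac{1+3\zeta}H,
\]
again contrary to \eqref{eq:close}. This proves the claim.

It follows that $w'\in\aff Q''$, so $\|w''\|\le\|w'\|$. Since $w''\in X$, we get
$w''=w'$. The barycentric coordinates of this point in $Q''$ are unique and
positive, so $Q''=Q_{\nu'}$.
\end{proof}

\section{From the parallelotope to base polytopes (Section \ref{sec:lower})}
For each $j\in\{0\}\cup J$, introduce two elements $j^+$ and $j^-$. Let $\iota$
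be the linear map with $\iota\one_j=\one_{j^+}-\one_{j^-}$. It multiplies inner
products by $2$.

Consider a digraph with capacities $c_{rr'}>0$ and a vector $\bar u$ on its
nodes. The function
\begin{equation}\label{eq:cutfn}
F(S)=\bar u(S)+\sum_{(r,r'):\ r\in S,\ r'\notin S}c_{rr'}
\end{equation}
is submodular, with Lov\'asz extension
$\bar u^\top x+\sum c_{rr'}\max\{x_r-x_{r'},0\}$. Hence
\[
B(F)=\bar u+\sum_{(r,r')}[0,c_{rr'}]\,(\one_r-\one_{r'}).
\]
If $x_r\ne x_{r'}$ for every arc, the greedy vertex at $x$ is unique. It uses
the arcs with $x_r>x_{r'}$ at full capacity, and no others.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:cut}}]
In \eqref{eq:param}, take $\zeta=1/(20b)$ and $R=5b/\theta$. Both
$1/\theta=200bK^2$ and $R$ are integers.

\emph{Splitting the generators.} For a target $j'$ of $j$, put
$C_{jj'}=K\theta H_j^2/H_{j'}$. Let $C_j=H_j-\sum_{j'}C_{jj'}$. Then
\begin{equation}\label{eq:split}
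z_0=2(-\one_0),\qquad
z_j=C_j\one_j+\sum_{j'}C_{jj'}(\one_j-\sigma_{j'j}\one_{j'}).
\end{equation}
Since $H_j<H_{j'}\le RH_j$ and $H_j\ge R^2$, we have
$K\theta R\le C_{jj'}\le K\theta H_j$. So all the coefficients in
\eqref{eq:split} are at least $2$. Call the vectors that they multiply the
\emph{pieces} of the generator.

We claim that at every node $\nu$, the inner product of $w=w_\nu$ with each
piece of $z_j$ is nonzero and has the sign of $y_j$. For the pieces $-\one_0$
and $\one_j$, this follows directly from Lemma~\ref{lem:state}. If $j'$ is a
target in the next level, then
\[
|w_{j'}|\le\frac2{H_{j'}}\le\frac4{RH_j}<\frac\theta{2H_j}\le|w_j|,
\]
so $w_j$ determines the sign. Now let $j'$ be the target in the same level, for
which the piece is $\one_j-\one_{j'}$. By Lemma~\ref{lem:signal}(b), there are
three cases.
\begin{itemize}
\item If $j$ is on and $j'$ is off, then $w_j<0<w_{j'}$.
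\item If $j$ is finished and $j'$ is on, then $w_j>0>w_{j'}$.
\item If both are off or both are finished, then $\xi_j,\xi_{j'}>0$ and
\[
\frac{\xi_{j'}}{\xi_j}\le\frac{1+\zeta}{1-\zeta}<1+\frac1{2b}
\le\frac{H_{j'}}{H_j},
\]
so $w_j>w_{j'}$.
\end{itemize}
This proves the claim.

\emph{The digraph.} The ground set consists of the elements $j^\pm$ and one
isolated element $*$, so $n=2m+3$. Replace each piece by the arcs in the table
below. Each arc has capacity equal to the coefficient of its piece in
\eqref{eq:split}.
\[
\begin{array}{c|c}
\text{piece}&\text{arcs}\\\hline
-\one_0&(0^-,0^+)\\
\one_j&(j^+,j^-)\\
\one_j-\one_{j'}&(j^+,j'^+),\ (j'^-,j^-)\\
\one_j+\one_{j'}&(j^+,j'^-),\ (j'^+,j^-)
\end{array}
\]
There are at most $7m+1$ arcs. In each row, the arc vectors $\one_r-\one_{r'}$
sum to the image of the piece under $\iota$. For every $w$, the inner product of
each of them with $\iota w$ has the same sign as that of the piece with $w$. Let
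\[
\phi=-\tfrac14(\one_{0^+}+\one_{0^-})+\tfrac18\one_*,\qquad
\bar u=\iota u+\phi,
\]
and define $F$ by \eqref{eq:cutfn}. The vector $\phi$ is orthogonal to every arc
vector and to the range of $\iota$.

\emph{The initial vertex.} The vector with entry $-1$ at $0$ and entry $1/H_j$
at each $j\in J$ has positive inner product with every piece. So the digraph is
acyclic, and $\bar u$ is a vertex of $B(F)$. We have
$\|\bar u\|^2=2\|u\|^2+\frac9{64}<1$. Any other vertex uses a nonempty set of
arcs at full capacity, and no other arcs. By acyclicity, some element is the
tail of a used arc and the head of none. Its coordinate exceeds $2-1=1$. Thus
$\bar u$ is the unique vertex of least norm.

\emph{The trajectory.} By the claim, the greedy vertex at
$x=-(\iota w_\nu+\phi)$ is unique. It uses exactly the arcs of the generators
$z_j$ with $j\in\{0\}\cup P(\nu)$, so it equals $\iota v_\nu+\phi$. Also
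$\|\iota w+\phi\|^2=2\|w\|^2+\|\phi\|^2$. Hence the map $w\mapsto\iota w+\phi$
preserves corrals and the minimum-norm points of convex and affine hulls. The
induction in Theorem~\ref{thm:traj} therefore applies, and gives
$w^{(i)}=\iota w_\nu+\phi$ for the $i$th node $\nu$. This proves item 1.

The pair $\{0^+,0^-\}$ is a connected component of the digraph. Changing only
the flow on its arc to $\frac12$ keeps $w^{(i)}$ in $B(F)$, and replaces
coordinate $0$ of $w_\nu$ by zero. So $e^{(i)}\ge(\frac12-2\theta^2)^2$. Every
point of $B(F)$ is $\phi$ plus a vector orthogonal to $\phi$, so
$e^{(1)}\le\|u\|^2\le\frac14+K^2\theta^2$. This proves item 2.

On the sets $\emptyset$, $\{0^+\}$, $\{0^-\}$ and $\{0^+,0^-\}$, the function
$F$ takes the values $0$, $\frac14$, $\frac54$ and $-\frac12$. Since $F$ is
additive over components, every minimizer contains $0^+$ and omits $*$. However,
\[
w^{(i)}_{0^+}\ge\tfrac14-2\theta^2>\tfrac18=w^{(i)}_*.
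\]
So every prefix that contains $0^+$ also contains $*$. This proves item 3.

\emph{Integrality.} Multiply $F$ by $8\,\theta^{-1}(2b)!\,R^{L+1}$. This clears
all denominators and scales all the iterates by the same factor. Before scaling,
there are $O(m)$ capacities, each at most $2bR^{L+1}$. Since $R=O(b^2L^2)$, the
stated bound on $\log\max_S|F(S)|$ follows.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:exp}}]
Up to an additive constant, a function of the form \eqref{eq:cutfn} is an
$s$-$t$ cut function, with the modular part represented by arcs at the
terminals. For $b=2$, Theorem~\ref{thm:cut} gives $n=12L+3$ and at least $2^L$
iterations. For $b=L$, it gives $n=O(L^3)$, $\log U=O(L\log L)$ and at least
$L^L$ iterations. Finally $U\ge2^L$, since $F(\{*\})\ge R^{L+1}$ after scaling.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sharp}}]
Fix a positive integer $k$ with $2k/(k+4)>2-\eta$. In \eqref{eq:param}, take
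$\zeta=\eta/20$, $b=L^k$ and $R=\lceil\sqrt b/\theta\rceil$. We will let
$L\to\infty$.

On the $n=2m+2$ elements $j^\pm$, take the arc $(0^-,0^+)$ with capacity $2$ and
the arcs $(j^+,j^-)$ with capacities $H_j$. Let $F$ be the cut function of this
matching. Then $B(F)$ is the image under $\iota$ of the box
$[-2,0]\times\prod_j[0,H_j]$.

Let $T$ be the linear map of $\R^n$ that satisfies
$T\iota=\iota\,\mathrm{diag}(1,I+E)$ and is the identity on the orthogonal
complement of the range of $\iota$. By Lemma~\ref{lem:orth}, $\|T-I\|\le\zeta$.
Define
\[
g(x)=\tfrac12\|T^{-\top}x\|^2+x^\top T^{-1}\iota u,
\qquad\text{so that}\qquad h(w)=-\tfrac12\|Tw+\iota u\|^2.
\]
Then $\kappa\le(1+\zeta)^2/(1-\zeta)^2\le1+\eta$. The affine bijection
$w\mapsto Tw+\iota u$ takes $B(F)$ to $\iota Z$, and takes the vertex $0$ to
$\iota u$. It turns the dual subproblems into minimum-norm-point problems. It
also preserves greedy vertices, because
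$\nabla h(w)^\top v=-(Tw+\iota u)^\top Tv$. By Theorem~\ref{thm:traj} and
Corollary~\ref{cor:oracle}(c), every greedy-cut method started at $0$ has
$e^{(i)}\ge0.99\,e^{(1)}>0$ for all $i\le b^L=L^{kL}$.

It remains to estimate $M/\delta$. By \cite[Theorems 1 and 2]{PR}, $\delta$ is
the least distance between a nonempty proper face and the convex hull of the
vertices outside that face. Our box has dimension $m+1$ and shortest edge
$\lambda=2\sqrt2$. A facet perpendicular to this edge shows that
$\delta\le\lambda$. Conversely, a face fixes at most $m+1$ of the orthonormal
coordinates of the box. The sum of the inward displacements in these coordinates
is an affine function with gradient of norm at most $\sqrt{m+1}$. It vanishes on
the face and is at least $\lambda$ at every other vertex. So
$\delta\ge\lambda/\sqrt{m+1}$. The longest edge has length $\lambda bR^{L+1}$,
and therefore
\[
bR^{L+1}\le M/\delta\le(m+1)\,bR^{L+1}.
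\]
For fixed $\eta$ we have $R=\Theta(L^{k/2+2})$, so
$\log(M/\delta)=(k/2+2+o(1))L\log L$. By the choice of $k$, it follows that
$L^{kL}\ge(M/\delta)^{2-\eta}$ for large $L$. Also
$n=O(L^{2k+1})\le\log^{2k+2}(M/\delta)$ for large $L$.
\end{proof}

\end{document}
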